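\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fb{{\mathfrak b}}
\newcommand\ft{{\mathfrak t}}
\newcommand\CB{{\mathcal B}}
\newcommand\CO{{\mathcal O}}
\newcommand\wS{{\widetilde S}}
\newcommand\el{\mathsf{ell}}
\newcommand\sgn{\mathsf{sgn}}
\newcommand\triv{\mathsf{triv}}
\newcommand\refl{\mathsf{refl}}
\newcommand\HP{\mathsf{HP}}
\newcommand\tr{\operatorname{tr}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Ind{\operatorname{Ind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{subsection}

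\begin{document}

\title[Formal degrees and Slodowy slices]{Formal degrees, elliptic fake
degrees, and differential forms on Slodowy slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciubotaru and Opdam conjectured that Lusztig's exotic Fourier transform
carries the elliptic fake degrees of a split $p$-adic group to the formal
degrees of its unipotent discrete series, and they checked this for the
exceptional groups by computing tables. We give a short proof which is valid
in all types. It consists in computing in two ways the Euler characteristic
of the Poisson complex of a Slodowy slice.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} In this paper, we prove the main conjecture of Ciubotaru and
Opdam \cite[\S4.5]{CO1}, which expresses the formal degrees of unipotent
discrete series representations as the exotic Fourier transform of the
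elliptic fake degrees (Theorem \ref{t:main}). We deduce it from a product
formula for Springer representations (Theorem \ref{t:product}), which holds
for every unipotent class in every semisimple group. The printed form of the
conjecture needs two normalizations, a sign in odd rank and an induction when
the dual group is a spin group; both are explained in Remark \ref{r:norm}.

The formal degrees themselves are given by adjoint gamma factors. This was
predicted in \cite{HII} and is a theorem of Reeder \cite{Re} for split
exceptional groups and of Opdam \cite{Op} for adjoint groups, see also
\cite{FOS}. In \cite{CO1}, the conjecture was established for the exceptional
groups by tabulating the elliptic fake degrees and comparing their Fourier
transforms with Reeder's formulas. We also take the gamma factor formula as
known. What we replace is the computation: our argument uses neither the
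classification of unipotent classes nor any table of characters or Green
functions, and it covers the classical groups at the same time.

A broader compatibility between Fourier transforms and parahoric restriction
is studied in \cite{MW,CO2,Ci,ACR}, with proofs that depend on the type of
the group. We do not use it or prove it, and we know of no earlier proof of
the conjecture in all types.

\subsection{} The idea is the following. Up to a simple factor, the gamma
factor is the graded Euler characteristic of the differential forms on a
Slodowy slice $S$, once these are graded so that the Poisson differential
preserves the grading. The simultaneous resolution $\wS$ of $S$ is a family of
symplectic manifolds over the Cartan subalgebra $\ft$. Its Poisson homology is
therefore built from the cohomology of the Springer fiber and the differential
forms on $\ft$, and it turns out to be free over $\bC[\ft]$. Freeness lets us
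compare $\wS$ with $S$ over the regular semisimple locus alone, where $\wS$ is
a Galois cover of $S$ and the comparison amounts to taking $W$-invariants.

For the regular unipotent class, the product formula is a specialization of
Solomon's theorem on invariant differential forms \cite{So}. The closest
precedent for the method is the work of Etingof and Schedler \cite{ES}, who
computed the zeroth Poisson homology of $S$, and the Poisson--de Rham homology
of its fibers over $\ft/W$, in terms of Springer fibers. They use the
Hotta--Kashiwara $D$-module together with two results which we need as well:
Brylinski's theorem on symplectic manifolds \cite{Br} and Slodowy's
trivialization of $\wS$ \cite{Sl}. The Dolbeault model of Poisson homology is
taken from Sti\'enon \cite{St}; its version with currents, including
pushforward, appears in Meng \cite{Me}.

\subsection{} Section \ref{s:ell} contains the definitions and the statement
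of the product formula, which is proved in section \ref{s:poisson}. In section
\ref{s:padic}, we derive the conjecture and work out two examples.

\section{Elliptic fake degrees}\label{s:ell}

\subsection{} Let $G^\vee$ be a connected complex semisimple group of rank
$l$, with Lie algebra $\fg$, Killing form $\kappa$, Cartan subalgebra $\ft$,
and Weyl group $W$. Determinants of elements of $W$ are taken on $\ft$. For
class functions $\sigma,\sigma'$ on $W$, put
\[
\langle\sigma,\sigma'\rangle^\el_W=\frac1{|W|}\sum_{w\in W}
\sigma(w)\sigma'(w)\det(1-w).
\]

\begin{definition}[{\cite[\S2.2]{CO1}}]
The elliptic fake degree of $\sigma$ is
\[
F_{[\sigma]}=(q-1)^l\Big\langle\sigma,\frac1{\det(1-q\,\cdot\,)}
\Big\rangle^\el_W.
\]
\end{definition}

If $\det(1-w)\ne0$, then $\det w=(-1)^l$. Hence
$F_{[\sigma\otimes\sgn]}=(-1)^lF_{[\sigma]}$.

\subsection{} For $x\in G^\vee$, set
$A(x)=Z_{G^\vee}(x)/Z_{G^\vee}(x)^0Z(G^\vee)$. Fix a unipotent element
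$u=\exp(e)$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$. Let $R$ be the
centralizer of the triple in $G^\vee$, so that $A(u)=R/R^0Z(G^\vee)$.

Let $\CB_u$ be the variety of Borel subalgebras containing $e$. Its cohomology
$H^\bullet(\CB_u)$, with complex coefficients, is zero in odd degrees
\cite{DLP}. It carries the Springer action of $A(u)\times W$, which we
normalize as in \cite{L1}, so that $H^0$ is trivial. Write
\[
H^\bullet(\CB_u)=\bigoplus_{\phi\in\widehat{A(u)}}\phi\boxtimes
H^\bullet(\CB_u)^\phi .
\]
For a semisimple element $s\in R$, denote by $H^\bullet(\CB_u)^s$ the class
function $w\mapsto\tr(sw,H^\bullet(\CB_u))$.

Decompose $\fg$ into irreducible $\mathfrak{sl}_2$-modules on each of which
$s$ is a scalar. Let the $i$-th summand have dimension $2j_i+1$ and scalar
$\zeta_i$. The number of summands is $n=\dim\fg^e$; write $n=l+2d$. Define
\begin{equation}\label{e:gamma}
\gamma_{s,u}(q)=q^d\prod_{i=1}^n\frac{1-\zeta_iq^{j_i}}{1-\zeta_iq^{j_i+1}}
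\in\bC(q^{1/2}).
\end{equation}
Because $\fg$ is self-dual, the multiset of pairs $(\zeta_i,j_i)$ is stable
under $\zeta\mapsto\zeta^{-1}$. In particular,
$\gamma_{s^{-1},u}=\gamma_{s,u}$.

\begin{theorem}\label{t:product}
For every unipotent $u\in G^\vee$ and every semisimple $s\in R$,
\[
\Big\langle H^\bullet(\CB_u)^s,\frac1{\det(1-q\,\cdot\,)}\Big\rangle^\el_W
=\gamma_{s,u}(q).
\]
\end{theorem}

Orthogonality of the characters of $A(u)$ then gives a closed formula for the
quantities tabulated in \cite[Appendix A]{CO1}.

\begin{corollary}\label{c:closed}
Choose a semisimple lift $s_y\in R$ of each $y\in A(u)$. Then
\[
F_{[H^\bullet(\CB_u)^\phi]}=\frac{(q-1)^l}{|A(u)|}\sum_{y\in A(u)}
\overline{\phi(y)}\,\gamma_{s_y,u}(q).
\]
\end{corollary}

\section{Poisson homology of Slodowy slices}\label{s:poisson}

\subsection{}\label{s:geometry} We work with complex manifolds. Let
$S=e+\fg^f$ be the Slodowy slice, and put
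\[
\widetilde\fg=\{(x,\fb):\fb\text{ a Borel subalgebra},\ x\in\fb\},\qquad
\wS=\{(x,\fb)\in\widetilde\fg:x\in S\}.
\]
There are maps $\psi:\wS\to S$, $(x,\fb)\mapsto x$, and $p:\wS\to\ft$,
$(x,\fb)\mapsto x\bmod[\fb,\fb]$. The group $R$ acts on $S$ and $\wS$, and so
does $\bC^\times$, by
\[
z\cdot(x,\fb)=(z^2\Ad(z^{-h})x,\ \Ad(z^{-h})\fb).
\]
These actions commute. The map $p$ is $R$-invariant and homogeneous of degree
$2$. The slice has linear coordinates $x_1,\dots,x_n$ centered at $e$ with
\begin{equation}\label{e:coords}
z^*x_i=z^{2j_i+2}x_i,\qquad s^*x_i=\zeta_ix_i.
\end{equation}
Let $\ft^\circ\subset\ft$ and $S^\circ\subset S$ be the sets of regular
semisimple elements, and let
$\wS^\circ=\psi^{-1}(S^\circ)=p^{-1}(\ft^\circ)$. We need three standard facts.

\begin{enumerate}
\item[(a)] The space $\wS$ is smooth of dimension $n$ and $\psi$ is proper.
The inclusion $\CB_u\subset\wS$ is a homotopy equivalence. The map $p$ is a
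submersion and a trivial $C^\infty$ fiber bundle (\cite[end of \S4.2]{Sl}, see
also \cite[\S5]{LNS}). The map $\wS^\circ\to S^\circ$ is a Galois covering
with group $W$. This action of $W$ commutes with $\bC^\times\times R$, and $p$
is equivariant for it.

\item[(b)] The Springer action on $H^\bullet(\CB_u)=H^\bullet(\wS)$ makes the
restriction $H^\bullet(\wS)\to H^\bullet(\wS^\circ)$ a $W$-map. Indeed, it is
defined by an action on $R\psi_*\bC$ which extends the covering action over
$S^\circ$ \cite{L1}.

\item[(c)] The slice $S$ has a holomorphic Poisson structure, which induces
the Kirillov--Kostant form on its intersections with adjoint orbits
\cite[\S3]{GG}. The fibers of $p$ form a holomorphic family of symplectic
manifolds of dimension $2d$. This makes $\wS$ a Poisson manifold, and
$\wS^\circ\to S^\circ$ is a Poisson map. Both Poisson structures are
$R$-invariant, and the symplectic form $\omega$ of the fibers satisfies
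$z^*\omega=z^2\omega$.
\end{enumerate}

We recall the reason for the assertions about $\wS$ in (c). Let $TN$ be a
Borel subgroup. Since $\widetilde\fg=T^*(G^\vee/N)/T$, the fibers of
$\widetilde\fg\to\ft$ are symplectic, with moment map $(x,\fb)\mapsto x$. Over
$\ft^\circ$, the moment map identifies them with adjoint orbits. Inside such a
symplectic fiber, over any point of $\ft$, the tangent space to $\wS$ is the
$\omega$-orthogonal of the vector fields coming from
$(\fg^f)^\perp=[f,\fg]$. On these vector fields, $\omega$ is
$\pm\kappa(x,[\,\cdot\,,\cdot\,])$. This form on $[f,\fg]$ is nondegenerate
for $x=e$, since $\fg=\fg^e\oplus[f,\fg]$, hence for all $x\in S$, since
$\bC^\times$ contracts $S$ to $e$. So $\omega$ stays nondegenerate on the
fibers of $p$. Invariance and homogeneity hold for the Kirillov--Kostant form,
and therefore everywhere by density.

\subsection{} Let $Y$ be one of $S,S^\circ,\wS,\wS^\circ$, and let $\iota$
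denote contraction with its Poisson bivector. The Koszul--Brylinski operator
$\delta=\iota\partial-\partial\iota$ maps smooth $(k,i)$-forms to
$(k-1,i)$-forms, and $D=\bar\partial+\delta$ has square zero \cite{Br,St}. We
place $(k,i)$-forms in degree $k-i$, so $D$ has degree $-1$.

By (c), $z^*\delta=z^{-2}\delta z^*$. Hence $D$ commutes with the twisted
action
\begin{equation}\label{e:twist}
\tau_z\alpha=z^{2d-2k}\,z^*\alpha,\qquad\alpha\text{ a $(k,i)$-form}.
\end{equation}
We say that $\alpha$ has \emph{weight} $m$ if $\tau_z\alpha=z^m\alpha$ for all
$|z|=1$.

\begin{definition}
$\HP(Y)$ is the homology of $D$ on the space of finite sums of smooth forms of
pure weight.
\end{definition}

The weight $m$ component of a form, or of a current, is split off by an
integral over the unit circle. All quasi-isomorphisms below commute with these
integrals, so they remain quasi-isomorphisms in each weight. By the
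Dolbeault--Grothendieck lemma, $\HP(Y)$ can also be computed with currents.
Since $S$ is Stein, $\HP(S)$ can be computed with holomorphic forms; by
\eqref{e:coords}, those of pure weight are polynomial.

For a $\bZ/2\bZ$-graded space $U=\bigoplus_{m\ge0}U_m$ with finite dimensional
weight spaces and an action of $s^*$, set
\[
\ch U=\sum_m q^{m/2}\big(\tr(s^*,U_m^{\mathsf{even}})
-\tr(s^*,U_m^{\mathsf{odd}})\big).
\]

\begin{lemma}\label{l:slice}
$\ch\HP(S)=\gamma_{s,u}(q)$.
\end{lemma}

\begin{proof}
By \eqref{e:coords} and \eqref{e:twist}, the form $1$ has weight $2d$,
multiplication by $x_i$ adds $2j_i+2$ to the weight, and multiplication by
$dx_i$ adds $2j_i$ and changes the parity. So $\ch$ of the complex of
polynomial forms is the product \eqref{e:gamma}. Passing to homology does not
change $\ch$.
\end{proof}

\subsection{} Next we compute $\HP(\wS)$ and $\HP(\wS^\circ)$ together. For
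$V=\ft$ or $\ft^\circ$, let $\CO_V$ be the span of the homogeneous holomorphic
functions on $V$, a function of degree $m$ having weight $2m$. Thus
$\CO_\ft=\bC[\ft]\subset\CO_{\ft^\circ}$.

\begin{proposition}\label{p:free}
There are a finite dimensional $\bZ/2\bZ$-graded $R\times W$-module $M$,
placed in weight $0$, and finite filtrations on $\HP(\wS)$ and
$\HP(\wS^\circ)$ with
\[
\gr\HP(p^{-1}V)=\CO_V\otimes M,\qquad V=\ft,\ \ft^\circ.
\]
The filtrations and the identifications are compatible with weights, parity,
the action of $R$, and restriction from $\ft$ to $\ft^\circ$. For
$V=\ft^\circ$ they are also compatible with $W$, which acts on both factors.
As virtual $R\times W$-modules,
\begin{equation}\label{e:M}
M^{\mathsf{even}}-M^{\mathsf{odd}}=\sum_a(-1)^a\,{\textstyle\bigwedge^a}\ft^*
\otimes H^\bullet(\CB_u).
\end{equation}
\end{proposition}

\begin{proof}
The Poisson bivector is tangent to the fibers of $p$. So for a holomorphic
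$a$-form $\beta$ on $V$, the operator $\iota$ commutes with $p^*\beta\wedge$,
and therefore
\begin{equation}\label{e:linear}
D(p^*\beta\wedge\alpha)=(-1)^a\,p^*\beta\wedge D\alpha .
\end{equation}
In particular, $D$ is $\CO_V$-linear and preserves the ideal $\mathcal F^a$
generated by the constant $a$-forms $\bigwedge^a\ft^*$. Let $E_r(V)$ be the
spectral sequence of this finite filtration.

\smallskip\noindent\emph{The first page.} Since $p$ is a submersion,
$\mathcal F^a/\mathcal F^{a+1}$ is the tensor product of $\bigwedge^a\ft^*$
with the Dolbeault resolution of the complex of relative holomorphic forms
$(\Omega^\bullet_{\wS/\ft},\delta)$ on $p^{-1}V$. Here $\delta$ is the
Koszul--Brylinski operator of the fibers. The factor $\bigwedge^a\ft^*$
contributes nothing to the weight, since the twist in \eqref{e:twist} cancels
the degree of $p$.

On a symplectic manifold of dimension $2d$, the symplectic star operator
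$*:\Omega^k\to\Omega^{2d-k}$ is an isomorphism which turns $\delta$ into the
exterior derivative, up to a sign depending only on $k$
\cite[Theorem 2.2.1]{Br}. This is an identity in Darboux coordinates, so it
holds for holomorphic forms on each fiber of $p$. Thus $*$ identifies
$(\Omega^\bullet_{\wS/\ft},\delta)$ with the relative de Rham complex. It
preserves parity and commutes with $\CO_V$, with $R$, and, over $\ft^\circ$,
with $W$. Rescaling $\omega$ by $c$ rescales $*$ by $c^{d-k}$ on $k$-forms.
Hence $z^**=z^{2d-2k}*z^*$, that is, $*$ turns the twisted action $\tau_z$
into the ordinary action $z^*$.

Now $V$ is Stein, and by (a), $p$ is topologically trivial with fibers
homotopy equivalent to $\CB_u$. By the relative Poincar\'e lemma
\cite[I.2.28]{De}, the map $\varphi\otimes[\eta]\mapsto[p^*\varphi\cdot\eta]$
is therefore an isomorphism from
$\{\text{holomorphic functions on }V\}\otimes H^\bullet(\wS)$ onto the
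hypercohomology of the relative de Rham complex on $p^{-1}V$. Each class in
$H^\bullet(\wS)$ has a circle-invariant representative $\eta$. We obtain
\[
E_1(V)=\CO_V\otimes M_1,\qquad
M_1={\textstyle\bigwedge^\bullet}\ft^*\otimes H^\bullet(\CB_u),
\]
where \emph{all of $M_1$ has weight $0$}. This identification has the
compatibilities in the statement; for $W$, this is (b).

\smallskip\noindent\emph{The later pages.} Suppose that
$E_r(V)=\CO_V\otimes M_r$ for both $V$, with the same compatibilities. The
differential $d_r$ preserves weights, so it preserves $M_r$, which is the
weight $0$ part of $E_r(\ft)=\bC[\ft]\otimes M_r$. It is also $\CO_V$-linear
and commutes with restriction. Hence $d_r=1\otimes d_r|_{M_r}$ for both $V$.
The odd map $d_r|_{M_r}$ commutes with $R\times W$, because $d_r$ does so on
$E_r(\ft^\circ)$. Thus $E_{r+1}(V)=\CO_V\otimes M_{r+1}$, where $M_{r+1}$ is
the homology of $M_r$.

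Take $M=M_\infty$. Formula \eqref{e:M} holds for $M_1$, and it is preserved at
each step.
\end{proof}

\subsection{} We now descend from $\wS$ to $S$.

\begin{proposition}\label{p:descent}
The space $\HP(S)$ has a finite filtration with
$\gr\HP(S)\cong(\bC[\ft]\otimes M)^W$, compatibly with weights, parity, and
the action of $R$.
\end{proposition}

\begin{proof}
As $\psi$ is proper, a smooth form $\alpha$ on $\wS$ has a pushforward
$\psi_*\alpha$, a current on $S$ of the same bidegree. The complement of
$\wS^\circ$ has measure zero. So $\psi_*\alpha$ is a locally integrable form,
given on $S^\circ$ by summing $\alpha$ over the $|W|$ sheets.

The maps $\psi^*$ and $\psi_*$ commute with $\partial$, $\bar\partial$, and
$\bC^\times\times R$. They commute with $\iota$ too: this is a pointwise
identity between locally integrable forms, and it holds over $S^\circ$ by (c).
Hence they induce maps between $\HP(S)$ and $\HP(\wS)$, with
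$\psi_*\psi^*=|W|$. So $P=|W|^{-1}\psi^*\psi_*$ is a projector on $\HP(\wS)$
whose image is isomorphic to $\HP(S)$. If
$\operatorname{res}:\HP(\wS)\to\HP(\wS^\circ)$ is the restriction, then the
description of $\psi_*$ over $S^\circ$ gives
\begin{equation}\label{e:average}
\operatorname{res}\circ P=\frac1{|W|}\sum_{w\in W}w^*\circ\operatorname{res}.
\end{equation}

By Proposition \ref{p:free}, $\gr(\operatorname{res})$ is the inclusion
$\bC[\ft]\otimes M\subset\CO_{\ft^\circ}\otimes M$. Since it is injective, a
class lies in a given step of the filtration if and only if its restriction
does. As $W$ preserves the filtration of $\HP(\wS^\circ)$, it follows from
\eqref{e:average} that $P$ preserves the filtration of $\HP(\wS)$, and that
$\gr P$ is the averaging operator of $W$ on $\bC[\ft]\otimes M$. Finally, for
a projector that preserves a filtration,
$\gr(\operatorname{im}P)=\operatorname{im}(\gr P)$.
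\end{proof}

\begin{proof}[Proof of Theorem \ref{t:product}]
The graded trace of $w$ on $\bC[\ft]$ is $1/\det(1-qw)$. By Lemma
\ref{l:slice}, Proposition \ref{p:descent}, and \eqref{e:M},
\[
\gamma_{s,u}(q)=\ch(\bC[\ft]\otimes M)^W=\frac1{|W|}\sum_{w\in W}
\tr(s^*w,H^\bullet(\CB_u))\,\frac{\det(1-w)}{\det(1-qw)}.
\]
Here $s^*$ is the action of $s^{-1}$. Replace $s$ by $s^{-1}$ and use
$\gamma_{s^{-1},u}=\gamma_{s,u}$.
\end{proof}

\section{Formal degrees and the exotic Fourier transform}\label{s:padic}

\subsection{} Let $\Gamma$ be a finite group, and let $M(\Gamma)$ be the set
of conjugacy classes of pairs $(y,\rho)$ with $y\in\Gamma$ and
$\rho\in\widehat{C_\Gamma(y)}$. Lusztig's matrix \cite[(4.14.3)]{L2} is
\[
\{(y,\rho),(y',\rho')\}=\frac1{|C_\Gamma(y)||C_\Gamma(y')|}
\sum_{\substack{g\in\Gamma\\ gy'g^{-1}\in C_\Gamma(y)}}
\rho(gy'g^{-1})\,\overline{\rho'(g^{-1}yg)}.
\]
The same expression makes sense for reducible $\rho$. For $y'=1$, it becomes
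\begin{equation}\label{e:column}
\{(y,\rho),(1,\rho')\}=\frac{\rho(1)}{|C_\Gamma(y)|}\,\overline{\rho'(y)}.
\end{equation}

\subsection{} Let $G$ be a split simple group of adjoint type over a
nonarchimedean local field with residue field of order $q$, and let $G^\vee$
be its dual group. Give an Iwahori subgroup volume $1$. An element
$x\in G^\vee$ is elliptic if its centralizer contains no nontrivial torus. By
\cite{KL,L3}, the unipotent discrete series representations $\pi_{s,u,\phi}$
are indexed by the conjugacy classes of pairs $(x,\phi)$, where $x=su$ is
elliptic and $\phi\in\widehat{A(x)}$.

We may choose the triple $(e,h,f)$ so that $s\in R$. Ellipticity then says
that no pair $(\zeta_i,j_i)$ equals $(1,0)$, and it forces $s$ to have finite
order. Put $s'=s\,q^{h/2}$ and
\[
m_x(q)=q^\nu\,\frac{\prod'_\alpha(\alpha(s')-1)}
{\prod'_\alpha(q\,\alpha(s')-1)}.
\]
Here $\alpha$ runs over the $2\nu$ roots of a maximal torus containing $s'$,
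and the primes indicate that vanishing factors are omitted.

\begin{theorem}[\cite{Re,Op}, see also \cite{FOS}]\label{t:HII}
The formal degree of $\pi_{s,u,\phi}$ is
\[
\hat\mu(\pi_{s,u,\phi})=\frac{\phi(1)}{|A(su)||Z(G^\vee)|}\,|m_{su}(q)|.
\]
\end{theorem}

\begin{lemma}\label{l:m}
If $su$ is elliptic, then $m_{su}(q)=(1-q)^l\gamma_{s,u}(q)$, and
$\gamma_{s,u}(q)>0$ for $q>1$.
\end{lemma}

\begin{proof}
The eigenvalues of $\Ad(s')$ are the numbers $\alpha(s')$ together with $l$
copies of $1$. They are also the numbers $\zeta_iq^k$ with
$k=-j_i,-j_i+1,\dots,j_i$. For each $i$ the products telescope, and we get
\[
m_{su}(q)=q^\nu(q-1)^l\prod_{i=1}^n
\frac{\zeta_iq^{-j_i}-1}{\zeta_iq^{j_i+1}-1}
=q^\nu(q-1)^l\prod_{i=1}^n(-\zeta_iq^{-j_i})\,
\frac{1-\zeta_i^{-1}q^{j_i}}{1-\zeta_iq^{j_i+1}}.
\]
None of these factors vanishes, by ellipticity. We have $(-1)^n=(-1)^l$, and
$\sum_i(2j_i+1)=2\nu+l$ gives $\sum_ij_i=\nu-d$. Moreover,
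$\prod_i\zeta_i=\det(s,\fg^e)=1$: indeed, $s$ has determinant $1$ on $\fg$,
and also on $\fg/\fg^e$, where it preserves the symplectic form
$\kappa(e,[\,\cdot\,,\cdot\,])$. The symmetry $\zeta\mapsto\zeta^{-1}$ now
gives the formula. In \eqref{e:gamma}, the factors with $\zeta_i=\pm1$ are
positive for $q>1$, and the others come in complex conjugate pairs.
\end{proof}

\subsection{} Suppose that $u$ is distinguished, that is, $R$ is finite. Put
$\Gamma_u=A(u)=R/Z(G^\vee)$. If $s\in R$ has image $y\in\Gamma_u$, then
$A(su)=Z_R(s)/Z(G^\vee)$ is a subgroup of $C_{\Gamma_u}(y)$.

In \cite[\S4.5]{CO1}, the representation $\pi_{s,u,\phi}$ is labelled by
$(y,\phi)\in M(\Gamma_u)$, with $s=1$ representing $y=1$. Its elliptic fake
degree $F^e$ is defined as follows. Specialize the Hecke algebra module of
Iwahori-fixed vectors at $q=1$, take the generalized eigenspace for the
trivial character of the translation lattice, and apply $F$ to this
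$W$-module. By \cite{Ka} and \cite[\S8]{Re}, that eigenspace is zero if
$s\neq1$, and it is $H^\bullet(\CB_u)^\phi\otimes\sgn$ if $s=1$. So the vector
of elliptic fake degrees is
\begin{equation}\label{e:vector}
F^e(y',\rho')=\begin{cases}
F_{[H^\bullet(\CB_u)^{\rho'}\otimes\sgn]},&y'=1,\\ 0,&y'\ne1.\end{cases}
\end{equation}
It vanishes on the labels without Iwahori-fixed vectors, so these may be kept
or dropped in the sum \eqref{e:main} below.

\begin{theorem}\label{t:main}
Let $\pi_{s,u,\phi}$ be a unipotent discrete series representation.
\begin{enumerate}
\item For arbitrary $u$, we have
\[
m_{su}(q)=(1-q)^l\Big\langle H^\bullet(\CB_u)^s,
\frac1{\det(1-q\,\cdot\,)}\Big\rangle^\el_W
\]
and
\[
(-1)^l\hat\mu(\pi_{s,u,\phi})=\frac{\phi(1)}{|A(su)||Z(G^\vee)|}
\sum_{\phi'\in\widehat{A(u)}}\phi'(s)\,
F_{[H^\bullet(\CB_u)^{\phi'}\otimes\sgn]}.
\]
\item Let $u$ be distinguished, let $y$ be the image of $s$ in $\Gamma_u$, and
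put $\rho=\Ind_{A(su)}^{C_{\Gamma_u}(y)}\phi$. Then
\begin{equation}\label{e:main}
(-1)^l\hat\mu(\pi_{s,u,\phi})=\frac1{|Z(G^\vee)|}
\sum_{(y',\rho')\in M(\Gamma_u)}\{(y,\rho),(y',\rho')\}\,F^e(y',\rho').
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The first formula combines Theorem \ref{t:product} with Lemma \ref{l:m}. Since
$H^\bullet(\CB_u)^s=\sum_{\phi'}\phi'(s)H^\bullet(\CB_u)^{\phi'}$, it can be
written as
\begin{equation}\label{e:sum}
\sum_{\phi'}\phi'(s)\,F_{[H^\bullet(\CB_u)^{\phi'}\otimes\sgn]}=m_{su}(q).
\end{equation}
By Lemma \ref{l:m}, $m_{su}(q)=(-1)^l|m_{su}(q)|$, so Theorem \ref{t:HII}
completes the proof of (1).

For (2), note that $\rho(1)/|C_{\Gamma_u}(y)|=\phi(1)/|A(su)|$. By
\eqref{e:column}, \eqref{e:vector}, and \eqref{e:sum} applied to $s^{-1}$, the
right side of \eqref{e:main} equals
\[
\frac{\phi(1)}{|A(su)||Z(G^\vee)|}\,m_{s^{-1}u}(q).
\]
Finally, $m_{s^{-1}u}=m_{su}$ by Lemma \ref{l:m}.
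\end{proof}

\begin{remark}\label{r:norm}
Formula \eqref{e:main} is the conjecture of \cite[\S4.5]{CO1}, and (1)
contains the two reformulations given there, now without the hypothesis that
$u$ is distinguished. Two points of comparison should be noted.

(i) In \cite{CO1}, Theorem \ref{t:HII} is written with $m_{su}(q)$ in place of
its absolute value. With that convention the signs $(-1)^l$ disappear. If
formal degrees are taken positive, the signs are needed, already for the
Steinberg representation of $PGL(2)$.

(ii) The labelling in \cite{CO1} presupposes that $A(su)=C_{\Gamma_u}(y)$, in
which case $\rho=\phi$. The subgroup $A(su)$ is the kernel of the homomorphism
$C_{\Gamma_u}(y)\to Z(G^\vee)$, $g\mapsto gsg^{-1}s^{-1}$. This is trivial for
$G_2$, $F_4$, $E_8$, where the center is trivial, and for $SL(n)$ and
$Sp(2n)$, where $R$ is abelian. It is trivial for $E_6$ and $E_7$ as well:
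there $\Gamma_u$ is $1$, $S_2$, or $S_3$, so $y$ is $1$ or generates its
centralizer. Thus $\rho=\phi$ unless $G^\vee$ is a spin group. For spin groups
the equality can fail. If $u\in Spin(9)$ has Jordan type $(5,3,1)$, then $R$
is nonabelian of order $8$, and $A(su)$ has index $2$ in $C_{\Gamma_u}(y)$ for
noncentral $s$. The induction in \eqref{e:main} accounts for this index.
\end{remark}

\subsection{} As an illustration, take the class $G_2(a_1)$ in $G_2$. Here
$R=S_3$ and $d=1$. The multiplicity spaces in $\fg$ are $\triv+\refl$ for
$j=1$ and $\sgn$ for $j=2$. For $s$ of order $1$, $2$, $3$, formula
\eqref{e:gamma} gives, in terms of cyclotomic polynomials,
\[
\gamma_{s,u}=\frac q{\Phi_2^2\Phi_3},\qquad \frac q{\Phi_2^2\Phi_6},\qquad
\frac q{\Phi_3\Phi_6}.
\]
By Corollary \ref{c:closed}, the elliptic fake degrees for
$\phi=\triv,\refl,\sgn$ are $(q-1)^2/(\Phi_2^2\Phi_3\Phi_6)$ times $q\Phi_3$,
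$-q^2$, $0$, in agreement with \cite[Appendix A]{CO1}.

\subsection{} For a class which is not distinguished, let $u\in Sp(4,\bC)$
have Jordan type $(2,2)$. Then $R=O(2)$ and $d=1$. For $s=1$, the pair $(1,0)$
occurs, so $\gamma_{1,u}=0$. For a reflection $s$, the pairs $(\zeta_i,j_i)$
are $(-1,0)$, $(1,1)$, $(1,1)$, $(-1,1)$, and $|A(su)|=|Z(G^\vee)|=2$. Hence
\[
\gamma_{s,u}=\frac{2q}{(1+q)^2(1+q^2)},\qquad
\hat\mu(\pi_{s,u,\phi})=\frac12\,\frac{q(1-q)^2}{(1+q)^2(1+q^2)},
\]
which is the value found in \cite[\S4.8]{CO1}.

\end{document}
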